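\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Dir}{\mathbf{D}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\title{On the uniqueness of Liouville Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

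\begin{abstract}
Liouville Brownian motion is built on the premise that the diffusion of a Liouville quantum gravity surface follows planar Brownian paths, the field acting only on its clock. We prove that there is no other choice. Consider a reversible, locally irreducible diffusion whose paths are locally determined by the surface and depend neither on the coordinates nor on the unit of length. Then its Dirichlet form is the Euclidean Dirichlet integral. Nothing is assumed about its invariant measure, its scaling exponents, its heat kernel, or its response to non-constant perturbations of the field. The result holds for every $Q>0$, hence also in the critical and supercritical phases.

If the diffusion is symmetric for the Liouville measure, it is therefore Liouville Brownian motion. In particular, this characterizes Brownian motion on the Brownian sphere. We also exclude drifts satisfying a sector condition. Finally, we show that the vanishing of the intrinsic metric, discovered by Garban, Rhodes and Vargas, cannot be cured by choosing another diffusion in this class.
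\end{abstract}

\section{Introduction}

A Liouville quantum gravity (LQG) surface is described by a Gaussian free field $X$, with the convention that $X$ and
\begin{equation}\label{coord}
\phi\cdot X=X\circ\phi+Q\ln|\phi'|
\end{equation}
describe the same surface when $\phi$ is conformal. For $Q=\frac2\gamma+\frac\gamma2$ and $\gamma\in]0,2[$, the formal metric tensor is $e^{\gamma X}dz^2$. Three objects have been attached to it: the Liouville measure $M$, a distance of some Hausdorff dimension $d_\gamma$, and a diffusion called {\it Liouville Brownian motion} \cite{GRV16,Ber}. Garban, Rhodes and Vargas \cite{GRV14} showed that the Dirichlet form of this diffusion is regular and is given on $L^2(M)$, up to the conventional factor $1/2$, by
$$\Dir(f)=\int_{\C}|\nabla f(x)|^2\,dx .$$
They then tried to extract the Liouville distance from this form, and found that its intrinsic metric is identically zero.

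The measure and the distance are known to be canonical, by the characterization theorems of Shamov \cite{Sha} and of Gwynne and Miller \cite{GM21a}. We know of no such theorem for the diffusion. The reason for putting the field in the clock alone is that the Dirichlet integral of a smooth surface is conformally invariant. Smooth analogies are not reliable here, however: for the distance they suggest the weight $e^{\gamma X/2}$, whereas the correct weight is $e^{\gamma X/d_\gamma}$. On fractals, resistances typically scale with an anomalous exponent. There are also natural competitors of $\Dir$, formally given by
\begin{equation}\label{competitor}
\int_\C e^{\beta X(x)}|\nabla f(x)|^2\,dx ,
\end{equation}
which correspond to diffusions whose paths do feel the field \cite{BDG,ABK}. Could an LQG surface carry another natural diffusion, whose Dirichlet form sees more of its geometry?

We show that it cannot. Let us say what ``natural'' means. We call {\it admissible} a strongly local regular Dirichlet form $(\Sigma,\F)$ on $L^2(\C,m)$, for {\it some} Radon measure $m$ with full support, whose part on each connected open set is irreducible. It describes a reversible diffusion that meets no impenetrable wall. We regard $\Sigma(f)=\Sigma(f,f)$ as a function on $C_c(\C)$, equal to $+\infty$ outside $\F$, and we write $\Sigma|_U$ for its restriction to $C_c(U)$.

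Multiplying $\Sigma$ and $m$ by the same constant does not change the diffusion, and changing $m$ only changes its clock. So the paths of the diffusion killed outside $U$ are encoded by $\Sigma|_U$ {\it up to a positive constant}. We write $\propto$ for equality up to such a constant, which may be random.

Let $X$ be the massive free field on $\C$. This choice is immaterial: on a bounded set, the usual variants of the free field, their conformal images and their shifts by smooth functions have equivalent laws (Lemma \ref{gff}).

\begin{definition}\label{def}
Let $Q>0$. An {\it intrinsic diffusion} is a measurable map $X\mapsto\Sigma_X$, with $\Sigma_X$ almost surely admissible, such that for each bounded connected open set $U$:
\begin{itemize}
\item[(A1)] (locality) there is a measurable map $\Psi_U$ such that $\Sigma_X|_U\propto\Psi_U(X|_U)$ almost surely;
\item[(A2)] (scale invariance) for each $c\in\R$, $\Psi_U(X+c)\propto\Psi_U(X)$ almost surely;
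\item[(A3)] (change of coordinates) for each M\"obius map $\phi$ with no pole in $\overline U$, almost surely the form $f\mapsto\Psi_U(\phi\cdot X)(f\circ\phi)$ is proportional to $\Psi_{\phi(U)}(X)$.
\end{itemize}
\end{definition}

Adding a constant to $X$ multiplies all areas by one constant and all distances by another. Thus (A2) says that the paths do not depend on the unit of length. Our main result is the following.

\begin{theorem}\label{main}
Let $Q>0$. For every intrinsic diffusion, almost surely there is $c(X)\in]0,\infty[$ such that
$$\F\cap C_c(\C)=H^1(\C)\cap C_c(\C)\qquad\text{and}\qquad \Sigma_X(f)=c(X)\int_\C|\nabla f(x)|^2\,dx$$
on this space. The diffusion is a time change of planar Brownian motion.
\end{theorem}

The characterizations of the measure and of the distance both prescribe the effect of adding a non-constant function to the field. For the diffusion, the analogous axiom would say that the paths do not feel the field, and would essentially assume the conclusion. Theorem \ref{main} has no such axiom. It also requires no moment bound and no Harnack inequality, and neither the measure $m$ nor the normalization of the energy is assumed to be local.

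Let us say that {\it the clock is intrinsic} if (A1) and (A3) also hold for the pair $(\Sigma_X,m_X)$, both entries being multiplied by the same constant. This expresses that the parametrized process is local and independent of the coordinates. Recall that the intrinsic metric of a Dirichlet form with energy measure $\Gamma$ is $d(x,y)=\sup\{f(x)-f(y);\ f\text{ continuous},\ \Gamma(f)\leq m\}$.

\begin{corollary}\label{cor}
Consider an intrinsic diffusion whose clock is intrinsic.
\begin{enumerate}
\item Almost surely, its intrinsic metric is identically zero.
\item If $Q=\frac2\gamma+\frac\gamma2$ with $\gamma\in]0,2[$ and $m_X=M$, then it is Liouville Brownian motion run at a deterministic constant speed.
\end{enumerate}
\end{corollary}

The axioms hold for any admissible diffusion whose paths in an open set are a measurable function of the internal LQG distance of this set, through a rule that commutes with isometries and ignores rescalings of the distance. This follows from the locality, Weyl scaling and conformal covariance of the distance \cite{GM21a,GM21b}. For $\gamma=\sqrt{8/3}$, LQG surfaces are locally those of the Brownian sphere \cite{MS,GM21a}. So the Brownian sphere carries, in this sense, only one Brownian motion.

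Most of the proof uses less than (A3). Call {\it self-similar diffusion of the free field} a map as in Definition \ref{def} for which (A3) is only required for the similarities $\phi(x)=ax+b$, $a\in\C^*$. By (A2), the value of $Q$ then plays no role. This is the class in which the forms \eqref{competitor} are expected to lie. We prove that it is governed by a single parameter.

\begin{theorem}\label{class}
Consider a self-similar diffusion of the free field.
\begin{enumerate}
\item One can multiply $\Sigma_X$ by a random constant so that $\Sigma_X|_U$ itself is determined by $X|_U$, for all bounded open $U$. This normalization is unique up to a deterministic constant. There is $\beta\in\R$ such that, for each $c\in\R$ and each similarity $\phi$, almost surely on bounded sets,
$$\Sigma_{X+c}=e^{\beta c}\,\Sigma_X,\qquad \Sigma_{X\circ\phi}(f\circ\phi)=\Sigma_X(f).$$
In particular there is no anomalous resistance exponent.
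\item Two normalized forms with the same $\beta$ satisfy $C^{-1}\Sigma_X\leq\Sigma'_X\leq C\Sigma_X$ on $C_c(\C)$ almost surely, for a deterministic $C$.
\item If $\beta=0$, then the normalized form is a deterministic multiple of $\Dir$.
\end{enumerate}
\end{theorem}

Reversibility can be relaxed. A diffusion that preserves $M$ without being symmetric is described by a bilinear form on $L^2(M)$, whose antisymmetric part represents a divergence-free drift.

\begin{theorem}\label{drift}
Let $\Sigma_X$ be admissible, and let $\A_X$ be an antisymmetric bilinear form on $\F\cap C_c(\C)$, measurable in $X$. Assume that $\A_X(f,g)=0$ when $f$ is constant near the support of $g$. Assume the sector condition $\A_X(f,g)^2\leq K\,\Sigma_X(f)\Sigma_X(g)$ for $f,g$ supported in a bounded set, where $K$ may depend on this set and on $X$. If (A1)--(A3) hold for the pair $(\Sigma_X,\A_X)$ up to a common constant, then $\A_X=0$ almost surely.
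\end{theorem}

Let us compare with earlier work. Liouville Brownian motion is known to be the limit of several specific random walks, notably on mated-CRT maps \cite{BG} and on FK--Ising and tree-weighted maps \cite{OA1,OA2}. See \cite{GMS,Hol} for related convergence results modulo time change, and \cite{AKKM} for heat kernel bounds in terms of the distance when $\gamma=\sqrt{8/3}$. These works study one given process, whereas we consider all local rules at once. The closest results in spirit are the uniqueness of Brownian motion on Sierpinski carpets \cite{BBKT} and on the gaskets of non-simple conformal loop ensembles \cite{MY}.

The proof has three steps. First, we produce a local normalization of the energy (Section \ref{s.norm}). The point is that a ratio of two distant capacities can be computed along any connected set joining them. This is an adaptation of an argument used by Schmidt \cite{Sch} for cocycles of multidimensional shifts. It yields two exponents, $\beta$ for the addition of constants and $\zeta$ for dilations, and M\"obius covariance gives $\zeta=\beta Q$.

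Second, we show that $\zeta=0$ (Section \ref{s.scales}). We compare $\Sigma_X$ with a regularization of \eqref{competitor}, much as Ding and Gwynne \cite{DG} compare LQG metrics with their regularizations. Then we use Keller's duality \cite{Kel}, whose lattice version is the starting point of \cite{BDG}.

Third, once $\beta=\zeta=0$, the form is comparable to $\Dir$, and a zero--one law identifies it (Section \ref{s.id}).

All comparisons rest on coverings by good annuli, an idea of Gwynne and Miller \cite{GM20} for metrics. To apply it to energies we use a gluing lemma (Lemma \ref{glue}), together with a selection of doubling scales as in non-homogeneous harmonic analysis \cite{Tol}.

\subsection{Notations}

We identify $\R^2$ with $\C$. We write $B(z,r)$ for open discs and $\osc_Sf=\sup_Sf-\inf_Sf$. ``Determined by'' means ``almost surely equal to a measurable function of''. A form is a lower semicontinuous function on each Polish space of continuous functions supported in a given compact set. A random form is called measurable if its infimum over each open subset of these spaces is a random variable. The quantities considered below are suprema or infima of jointly measurable functions over Polish spaces, so they are measurable for the completed $\sigma$-fields. The main symbols are listed in Appendix \ref{index}.

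\section{Circuits and gluing for planar Dirichlet forms}

There is no free field in this section, and $\Sigma$ is a fixed admissible form.

\subsection{Background on energy measures}

We use the following facts from \cite[\S1.4, \S3.2, \S4.4]{FOT}. The space $\F_c=\F\cap C_c(\C)$ is an algebra. For $K$ compact in an open set $V$, it contains a cutoff $0\leq\chi\leq1$ supported in $V$ and equal to $1$ near $K$. We denote by $\F_{loc}(V)$ the continuous functions on $V$ that agree near each point with an element of $\F_c$. Those with compact support belong to $\F_c$.

Each $f\in\F_c$ has an energy measure $\Gamma(f)$ of total mass $\Sigma(f)$. For $0\leq\varphi\in\F_c$,
\begin{equation}\label{energy}
\int\varphi\,d\Gamma(f)=\Sigma(f,\varphi f)-\tfrac12\Sigma(f^2,\varphi)\geq\limsup_{t\to0}\frac1{2t}\iint\varphi(x)\big(f(x)-f(y)\big)^2P_t(x,dy)\,m(dx),
\end{equation}
where $P_t$ is the semigroup. Energy measures obey the chain rule and satisfy $\Gamma(f\vee g)\leq\Gamma(f)+\Gamma(g)$. Moreover $\Gamma(f)=\Gamma(g)$ on any open set where $f-g$ is constant, so $\Gamma$ extends to $\F_{loc}(V)$. By \eqref{energy}, $\Sigma|_V$ determines $\F_{loc}(V)$ and the energy measures on $V$. Finally, since the form is closed, $\Sigma$ is lower semicontinuous for uniform convergence with supports in a fixed compact set.

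\subsection{Paths of small oscillation}

The next lemma is the only quantitative use of irreducibility. Its proof is the forward--backward martingale argument of Lyons and Zheng \cite{LZ}, in the discrete form of \cite{NPSS}.

\begin{lemma}\label{cross}
Let $R$ be a bounded connected open set, $O_1,O_2\subset R$ non-empty open sets, and $V$ an open neighbourhood of $\overline R$. There is $C<\infty$ such that, for every $f\in\F_{loc}(V)$, some path $\ell\subset R$ from $O_1$ to $O_2$ satisfies $(\osc_\ell f)^2\leq C\,\Gamma(f)(V)$.
\end{lemma}

\begin{proof}
After multiplying by a cutoff and shrinking $V$, we may assume $f\in\F_c$. Let $Y$ be the diffusion, $\tau$ its exit time from $R$ and $P^R_t$ the killed semigroup. By irreducibility, there is $T$ such that $\Pb_m(Y_0\in O_1,\,Y_T\in O_2,\,T<\tau)>0$. Paths are continuous before $\tau$, so it suffices to prove that
\begin{equation}\label{max}
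\E_m\big[(\osc_{Y[0,T]}f)^2;\,T<\tau\big]\leq144\,T\,\Gamma(f)(V).
\end{equation}
Put $\delta=T/(2N)$. The Markov kernel $K=P^R_\delta+(1-P^R_\delta1)\,\mathrm{Id}$ on $R$ is reversible for the finite measure $m|_R$. Let $Z$ be the corresponding chain started from $m|_R$. Its law dominates that of $(Y_{k\delta})_{k\leq2N}$ on $\{T<\tau\}$. By \eqref{energy}, with $\varphi$ a cutoff between $R$ and $V$,
$$e:=\E\big[(f(Z_1)-f(Z_0))^2\big]\leq2\delta\big(\Gamma(f)(V)+o(1)\big)\qquad(N\to\infty).$$
For odd $k$, write
$$f(Z_{k+1})-f(Z_{k-1})=\big[f(Z_{k+1})-Kf(Z_k)\big]-\big[f(Z_{k-1})-Kf(Z_k)\big].$$
The first brackets are martingale differences, and the second ones are martingale differences for the reversed chain. Each has second moment at most $e$. Doob's inequality gives
$$\E\big[\max_{j\leq N}(f(Z_{2j})-f(Z_0))^2\big]\leq(2+4)^2Ne .$$
Letting $N\to\infty$ along powers of $2$ proves \eqref{max}.
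\end{proof}

For $z\in\C$ and $r>0$, set
$$A(z,r)=\{r/2<|x-z|<7r\},\qquad A^+(z,r)=\{r/4<|x-z|<8r\}.$$
A {\it $(z,r)$-circuit} is a compact connected subset of $\{3r\leq|x-z|\leq6r\}$ that separates $z$ from infinity. The set of these circuits is compact for the Hausdorff distance. A {\it $(z,r)$-cutoff} is a function $\psi\in C_c(B(z,2r))$ with $0\leq\psi\leq1$ and $\psi=1$ on $B(z,r)$.

Let $\sC(z,r)$ be the infimum of $\Sigma(\psi)$ over $(z,r)$-cutoffs. Let $\sL(z,r)$ be the smallest constant such that
\begin{equation}\label{loop}
\min_{\ell\ (z,r)\text{-circuit}}(\osc_\ell f)^2\leq\sL(z,r)\,\Gamma(f)(A(z,r))\qquad\text{for all }f\in\F_c .
\end{equation}

\begin{lemma}\label{CL}
We have $0<\sC(z,r)<\infty$ and $\sL(z,r)<\infty$. Both numbers are functions of $\Sigma|_{A^+(z,r)}$, and $\sC(z,r)$ is also a function of $\Sigma|_{B(z,2r)}$.
\end{lemma}

\begin{proof}
Take $z=0$ and $r=1$. The number $\sC$ is finite by regularity. It is positive by Lemma \ref{cross}, applied to paths from $B(0,1)$ to the outside of $B(0,2)$.

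Next apply Lemma \ref{cross} to the rectangle $]-4.2,4.2[\times]3,4[$, with end regions $\{x_1<-4\}$ and $\{x_1>4\}$, and to its rotations by multiples of $\pi/2$. Consecutive paths intersect, and the union of the four paths is a circuit. Hence $\sL<\infty$.

Let $\chi\in\F_c$ be supported in $A^+$ and equal to $1$ on $A$. Replacing $f$ by $\chi f$ changes neither side of \eqref{loop}. Likewise, a $(0,1)$-cutoff $\psi$ lies in $\F_c$ if and only if $\chi\psi$ does, and then $\Sigma(\psi)=\Gamma(\chi\psi)(A)$. So both numbers are functions of $\Sigma|_{A^+}$. The last claim is clear.
\end{proof}

\subsection{A gluing lemma}

We now approximate an arbitrary continuous function by a function of finite energy. Only circuits enter the bound, and the discs may have very different sizes.

\begin{lemma}\label{glue}
Let $f$ be continuous on $\C$. Let $B(z_i,r_i)$, $1\leq i\leq N$, be discs with $r_i\leq\eps$ that cover an open set $V$. For each $i$, let $\ell_i$ be a $(z_i,r_i)$-circuit and $\psi_i\in\F_c$ a $(z_i,r_i)$-cutoff. Then there is $\tilde f\in\F_{loc}(V)$ such that $\tilde f(x)\in f(\overline B(x,7\eps))$ for all $x\in V$, and
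$$\Gamma(\tilde f)(V)\leq\sum_{i=1}^N(\osc_{\ell_i}f)^2\,\Sigma(\psi_i).$$
\end{lemma}

\begin{proof}
We first flatten $f$ inside the circuits. Let $O_i$ be the component of $\C\setminus\ell_i$ containing $z_i$, so that $B(z_i,3r_i)\subset O_i\subset\overline B(z_i,6r_i)$. For a continuous function $g$, let $\pi$ be the nearest-point projection of $\R$ onto the interval $g(\ell_i)$. Define $T_ig=\pi\circ g$ on $O_i$ and $T_ig=g$ elsewhere. Since $\partial O_i\subset\ell_i$, the function $T_ig$ is continuous.

Let $S$ be connected. If $S\subset O_i$, then $\osc_ST_ig\leq\osc_Sg$. If $S\not\subset O_i$, we claim that $T_ig(S)\subset g(S)$. This is obvious if $S$ misses $O_i$. Otherwise $S$ meets $\ell_i$, so the intervals $g(S)$ and $g(\ell_i)$ intersect, and $\pi$ maps $g(S)$ into itself. In all cases, $T_i$ does not increase the oscillation on a connected set.

Put $v=T_N\cdots T_1f$ and $D_i=B(z_i,2r_i)$. Just after step $i$, the oscillation on $D_i$ is at most the current oscillation on $\ell_i$. Therefore
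$$\omega_i:=\osc_{D_i}v\leq\osc_{\ell_i}f .$$
A disc of radius $7\eps$ is contained in no $O_i$, so $v(\overline B(x,7\eps))\subset f(\overline B(x,7\eps))$ for all $x$.

Now define
$$g_i=\inf_{D_i}v+\omega_i\psi_i\ \text{ on }D_i,\qquad\tilde f(x)=\max\{g_i(x);\ x\in D_i\}.$$
We have $g_j\geq v$ on $B(z_j,r_j)$, and $g_i\leq v$ wherever $\psi_i=0$. Let $x\in V$, say $x\in B(z_j,r_j)$. If $x\notin D_i$, then $\psi_i$ vanishes near $x$, so that $g_i\leq v\leq g_j$ at the points of $D_i$ near $x$. Thus, in a neighbourhood of $x$, $\tilde f$ is the maximum of the functions $g_i$ such that $x\in D_i$. It follows that $\tilde f\in\F_{loc}(V)$ and $\Gamma(\tilde f)\leq\sum_i\omega_i^2\,\Gamma(\psi_i)$ on $V$. Finally $g_i(x)\in v(\overline D_i)\subset v(\overline B(x,7\eps))$ for $x\in D_i$.
\end{proof}

\section{Local normalization of the Dirichlet form}\label{s.norm}

\subsection{Background on the free field}

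The field $X$ has covariance $2\pi(1-\Delta)^{-1}$, and its Cameron--Martin space is $H^1(\C)$. We also use the field $h=h^0+\mathcal N$. Here $h^0$ is the massless whole-plane free field with mean zero on the unit circle, and $\mathcal N$ is an independent standard Gaussian variable. We denote by $h_r(z)$ the average of $h$ on $\partial B(z,r)$.

\begin{lemma}\label{gff}
\begin{enumerate}
\item Let $U$ be bounded and open. Let $\phi$ be conformal and $g$ be smooth in a neighbourhood of $\overline U$. The restrictions to $U$ of $X$, $h$ and $X\circ\phi+g$ have equivalent laws.
\item If $U_1,\dots,U_k$ are bounded open sets with disjoint closures, the law of $(X|_{U_1},\dots,X|_{U_k})$ is equivalent to the product of its marginals.
\item Let $K$ be compact and let $G$ be a random variable. Assume that, for every closed disc $D$ of radius at most $1$ disjoint from $K$, $G$ is determined by $X|_{\C\setminus D}$. Then $G$ is determined by $X|_V$ for every open $V\supset K$. If $K$ is finite, $G$ is almost surely constant.
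\end{enumerate}
\end{lemma}

\begin{proof}
The first two items are standard. On a bounded neighbourhood $W$ of $\overline U$, each field is a Dirichlet field plus an independent smooth function. On $U$, the smooth function is removed by the Cameron--Martin theorem. The massless Dirichlet field is conformally invariant, and it is equivalent to the massive one because the Green operator of $W$ is Hilbert--Schmidt. For item 2, take for $W$ a union of disjoint neighbourhoods of the $\overline U_i$.

For item 3, we have $G(X+g)=G(X)$ almost surely whenever $g$ is smooth and supported in one of the discs $D$. By a partition of unity and quasi-invariance, this extends to all $g\in C_c^\infty(\C\setminus K)$. Let $H_0$ be the closure of this space in $H^1(\C)$. Expand $X$ in an orthonormal basis made of a basis of $H_0^\perp$ and a basis of $H_0$ chosen in $C_c^\infty(\C\setminus K)$. By Fubini's theorem, $G$ does not depend on any finite set of $H_0$-coordinates. By Kolmogorov's zero--one law, it is determined by the $H_0^\perp$-coordinates.

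If $g\in H_0^\perp$, then $(1-\Delta)g$ is supported in $K$. By mollification, the corresponding coordinate is determined by $X|_V$. If $K$ is finite, then $H_0=H^1(\C)$, because points have zero capacity.
\end{proof}

\subsection{Construction of the normalization}

We call a random form {\it strictly local} if its restriction to $C_c(U)$ is determined by $X|_U$ for every bounded open $U$.

\begin{proposition}\label{norm}
Under (A1), there is a positive random variable $\lambda(X)$ such that $\lambda(X)\Sigma_X$ is strictly local. If two strictly local admissible forms are almost surely proportional on a connected open set, their ratio is deterministic.
\end{proposition}

\begin{proof}
Fix $z_1,z_2,z_3$ at mutual distances at least $10$. Put $C_j=\sC_X(z_j,1)\in]0,\infty[$ and $Y_j=X|_{B(z_j,3)}$.

Let $D$ be a closed disc disjoint from $K=\overline B(z_i,2)\cup\overline B(z_j,2)$. For large $\rho$, the set $U=B(0,\rho)\setminus D$ is connected and contains $K$. By (A1), the ratio $C_i/C_j$ is determined by $X|_U$. Lemma \ref{gff}(3) then gives measurable functions $F_{ij}$ such that
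$$\ln C_i-\ln C_j=F_{ij}(Y_i,Y_j)\qquad\text{almost surely.}$$
By Lemma \ref{gff}(2), the identity $F_{12}(y_1,y_2)=F_{13}(y_1,y_3)-F_{23}(y_2,y_3)$ holds almost everywhere for the product of the marginal laws. Freezing a typical $y_3$, we get
$$\ln C_1-\ln C_2=G_1(Y_1)-G_2(Y_2)$$
for some measurable $G_1,G_2$. Multiply $\Sigma_X$ by $e^{G_1(Y_1)}/C_1$. After this, $C_j=e^{G_j(Y_j)}$ for {\it both} $j=1$ and $j=2$.

Let $W$ be a bounded open set, and let $D$ be a closed disc of radius at most $1$ disjoint from $\overline W$. The disc $D$ misses $\overline B(z_j,3)$ for at least one $j\in\{1,2\}$. For large $\rho$, the connected set $U=B(0,\rho)\setminus D$ contains $W$ and $B(z_j,3)$. The field on $U$ determines $\Sigma_X|_U$ up to a constant, and it also determines $C_j$, which fixes this constant. So $\Sigma_X|_W$ is determined by $X|_{\C\setminus D}$. By Lemma \ref{gff}(3), it is determined by $X|_V$ for every open $V\supset\overline W$. Exhausting $V$ by such sets $W$ proves strict locality.

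For the last claim, the ratio of the two forms equals the ratio of their capacities $\sC(z,r)$, for any small disc. It is therefore determined by the restriction of $X$ to each of two discs with disjoint closures. By Lemma \ref{gff}(2), it is constant.
\end{proof}

From now on $\Sigma_X$ is strictly local. By Lemma \ref{gff}(1), it can be evaluated on bounded sets at $h$, at $X+c$ and at $\phi\cdot X$.

\subsection{The two exponents}

\begin{proposition}\label{expo}
For a self-similar diffusion of the free field, there are $\beta,\zeta\in\R$ such that, for each $c\in\R$ and each $\phi(x)=ax+b$, almost surely on bounded sets,
\begin{equation}\label{scaling}
\Sigma_{X+c}=e^{\beta c}\,\Sigma_X,\qquad\Sigma_X(f)=|a|^\zeta\,\Sigma_{X\circ\phi}(f\circ\phi).
\end{equation}
For an intrinsic diffusion, $\zeta=\beta Q$.
\end{proposition}

\begin{proof}
Let $\phi$ be a map for which (A3) holds, and let $c\in\R$. The form $f\mapsto\Sigma_{\phi\cdot X+c}(f\circ\phi)$ is strictly local on the connected set $\C\setminus\{\phi(\infty)\}$. By (A2) and (A3), it is proportional to $\Sigma_X$ on relatively compact connected open subsets. By Proposition \ref{norm}, the ratio is a deterministic constant $\kappa(\phi,c)>0$, which does not depend on the subset.

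Since $\psi\cdot(\phi\cdot X)=(\phi\circ\psi)\cdot X$, testing on a small disc shows that $\kappa$ is a group homomorphism. On similarities it is measurable, because it is the almost sure value of
$$\sC_{\phi\cdot X+c}(0,1)\big/\sC_X(b,|a|),$$
which is jointly measurable in $(a,b,c,X)$. Translations are commutators and rotations form a compact group. Hence $\kappa(\phi,c)=|a|^se^{\beta c}$ for some $s,\beta\in\R$. As $\phi\cdot X=X\circ\phi+Q\ln|a|$, this is \eqref{scaling} with $\zeta=\beta Q-s$.

For an intrinsic diffusion, $\kappa(\cdot,0)$ is a homomorphism from the M\"obius group to $]0,\infty[$. This group is equal to its commutator subgroup. So $\kappa(\cdot,0)=1$ and $s=0$.
\end{proof}

\section{Comparison of Dirichlet forms across scales}\label{s.scales}

In this section the forms are normalized self-similar diffusions. Everything takes place in bounded sets, so we may and do replace $X$ by $h$.

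\subsection{Good scales}

We use the following estimate \cite[Lemma 3.1]{GM20}.

\begin{lemma}\label{indep}
Let $0<s_1<s_2<1$ and $\alpha>0$. There are $p<1$ and $C<\infty$ with the following property. Let $R_{k+1}\leq s_1R_k$, and let $E_k$ be an event determined by the restriction of $h-h_{R_k}(z)$ to $\{s_1R_k<|x-z|<s_2R_k\}$, with $\Pb(E_k)\geq p$. Then, for every $N$, the probability that fewer than $3N/4$ of the events $E_1,\dots,E_N$ occur is at most $Ce^{-\alpha N}$.
\end{lemma}

Put $r_k=64^{-k}$ and
$$w(z,r)=r^\zeta e^{\beta h_{16r}(z)} .$$
We say that $(z,r)$ is {\it $\Lambda$-good} if $\sC_h(z,r)<\Lambda\,w(z,r)$ and $\sL_h(z,r)<\Lambda/w(z,r)$.

\begin{lemma}\label{good}
Fix $\delta\in]0,1]$ and one or two forms. There is a deterministic $\Lambda$ such that the following holds almost surely, for every $\rho$ and all large $n$. For each $z\in r_{3n}\Z^2\cap B(0,\rho)$, the pair $(z,r_k)$ is $\Lambda$-good for these forms for at least three quarters of the integers $k\in[n,(1+\delta)n]$.
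\end{lemma}

\begin{proof}
Put $y=(h(z+r\,\cdot)-h_{16r}(z))|_{A^+(0,1)}$ and $c=h_{16r}(z)$. By Lemma \ref{CL} and \eqref{scaling},
$$\sC_h(z,r)/w(z,r)=e^{-\beta c}\,\sC_{y+c}(0,1).$$
Given $y$, the variable $c$ has a positive density, because of $\mathcal N$. By \eqref{scaling} and Fubini's theorem, the right-hand side is therefore almost surely a fixed function of $y$. The same holds for $\sL_h(z,r)w(z,r)$.

The law of $y$ does not depend on $(z,r)$, and both functions are finite. So the probability of being $\Lambda$-good tends to $1$ as $\Lambda\to\infty$, uniformly in $(z,r)$. Apply Lemma \ref{indep} with $R_k=16r_k$, $s_1=1/64$, $s_2=1/2$ and $\alpha=7\delta^{-1}\ln64$. There are $O(64^{6n})$ points $z$, and we conclude by the Borel--Cantelli lemma.
\end{proof}

We will use this lemma as follows. Given a bounded set $V$, choose one good radius $r_k$ for each grid point $z$ near $V$. The discs $B(z,r_k/5)$ cover $V$. By Vitali's lemma we can extract pairs $(z_i,\rho_i)$ among them such that
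\begin{equation}\label{vitali}
\text{the discs }B(z_i,\rho_i/5)\text{ are disjoint, and the discs }B(z_i,\rho_i)\text{ cover }V.
\end{equation}
Discs of a given radius have bounded overlap, and there are at most $n+1$ radii. So each point lies in $O(n)$ of the discs $B(z_i,7\rho_i)$.

\subsection{Why the resistance exponent vanishes}

\begin{proposition}\label{zeta}
For every self-similar diffusion of the free field, $\zeta=0$.
\end{proposition}

\begin{proof}
Suppose $\zeta\neq0$. Put $\eps=r_n$ and tile the plane with the squares of $\eps\Z^2$. On a square with centre $x'$, set $a_n=e^{\beta h_\eps(x')}$. Let $\mathsf S=]-1,1[^2$ and
$$\mathcal K_n=\inf\Big\{\int_{\mathsf S}a_n|\nabla f|^2\,dx;\ f\in H^1(\mathsf S),\ f=0\text{ on the left side},\ f=1\text{ on the right side}\Big\}.$$
We recall Keller's duality. If $f$ is the minimizer, then $\mathcal K_n^{-1}a_n\nabla f$ rotated by $\pi/2$ is a gradient. Its potential is the minimizer of the top--bottom problem for the conductivity $1/a_n$, and has energy $1/\mathcal K_n$. The law of $h$ is invariant under $h\mapsto-h$ and under rotation by $\pi/2$. So $\mathcal K_n$ and $1/\mathcal K_n$ have the same law, and
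\begin{equation}\label{half}
\Pb(\mathcal K_n\leq1)\geq\tfrac12,\qquad\Pb(\mathcal K_n\geq1)\geq\tfrac12 .
\end{equation}

Choose $\delta\in]0,1]$ with $|\zeta|\delta+5|\beta|\sqrt\delta\leq|\zeta|/2$. If $k\in[n,(1+\delta)n]$ and $|z-x'|\leq8\eps$, the centred Gaussian variable $h_{16r_k}(z)-h_\eps(x')$ has variance at most $\delta\ln\frac1\eps+O(1)$. For large $n$, its absolute value exceeds $5\sqrt\delta\ln\frac1\eps$ with probability at most $\eps^{10}$. There are $O(n\eps^{-6})$ triples $(z,k,x')$ with $z\in r_{3n}\Z^2\cap B(0,10)$. Hence, almost surely for large $n$, for all such $z$ and $k$,
\begin{equation}\label{weights}
\eps^{\zeta+|\zeta|/2}a_n(x)\leq w(z,r_k)\leq\eps^{\zeta-|\zeta|/2}a_n(x)\qquad\text{for }x\in B(z,7r_k).
\end{equation}
Below, $C$ denotes deterministic constants, and we use coverings \eqref{vitali} by good discs.

\medskip\noindent{\it Case $\zeta>0$.} Suppose $\mathcal K_n\leq1$. Choose a Lipschitz function $f$, admissible in the definition of $\mathcal K_n$, with weighted energy at most $2$. Extend it to the strip $\{|x_2|\leq1\}$ by $0$ on the left and $1$ on the right, and then continuously to $\C$. Cover $V=]-3,3[\times]-\frac12,\frac12[$ as in \eqref{vitali}.

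By the Cauchy--Schwarz inequality and averaging over the radius, some circle $\ell_i$ with centre $z_i$ and radius in $[3\rho_i,6\rho_i]$ satisfies
$$(\osc_{\ell_i}f)^2\leq4\pi\int_{B(z_i,7\rho_i)}|\nabla f|^2\,dx .$$
Take cutoffs with $\Sigma_h(\psi_i)\leq\Lambda w(z_i,\rho_i)$. Lemma \ref{glue} gives $\tilde f\in\F_{loc}(V)$, equal to $0$ for $x_1<-2$ and to $1$ for $x_1>2$. By \eqref{weights} and the bound on overlaps,
$$\Gamma_h(\tilde f)(V)\leq C\sum_iw(z_i,\rho_i)\int_{B(z_i,7\rho_i)}|\nabla f|^2\,dx\leq Cn\,\eps^{\zeta/2}.$$
The right-hand side tends to $0$. By Lemma \ref{cross}, the energy on $V$ of such a function is bounded below by a positive random constant that does not depend on $n$. So almost surely $\mathcal K_n>1$ for all large $n$. This contradicts \eqref{half}.

\medskip\noindent{\it Case $\zeta<0$.} By regularity, there is $f\in\F_c$ equal to $0$ near the left side of $\mathsf S$ and to $1$ near the right side. Cover a neighbourhood $V$ of $\overline{\mathsf S}$ as in \eqref{vitali}. Since the discs are good, there are circuits with
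$$(\osc_{\ell_i}f)^2\leq\Lambda\,w(z_i,\rho_i)^{-1}\,\Gamma_h(f)(B(z_i,7\rho_i)).$$
We apply Lemma \ref{glue} to the admissible form $\int a_n|\nabla\cdot|^2dx$, with cutoffs of gradient at most $2/\rho_i$. By \eqref{weights}, these cutoffs have energy at most $C\eps^{|\zeta|/2}w(z_i,\rho_i)$. For large $n$, the function $\tilde f$ has the right boundary values, so
$$\mathcal K_n\leq Cn\,\eps^{|\zeta|/2}\,\Sigma_h(f)\longrightarrow0\qquad\text{almost surely.}$$
This also contradicts \eqref{half}.
\end{proof}

\subsection{Comparison up to constants}

In the previous proof we could afford the factor $n$ coming from overlaps. We now remove it by choosing the scales according to the function to be approximated.

\begin{proposition}\label{compare}
Let $\Sigma$ and $\Sigma'$ be normalized self-similar diffusions with the same $\beta$. There is a deterministic $C$ such that, almost surely, $\Sigma'_h(f)\leq C\,\Sigma_h(f)$ for all $f\in C_c(\C)$.
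\end{proposition}

\begin{proof}
By Proposition \ref{zeta}, the two forms have the same weight $w$. We work on the almost sure event of Lemma \ref{good} for both forms, with $\delta=1$. Let $f\in\F_c$ be supported in $B(0,\rho-1)$, and set $V=B(0,\rho)$ and
$$\nu_n=\Gamma_h(f)+r_n\,dx .$$
For any $z$ and large $n$,
$$\prod_{k=n}^{2n}\frac{\nu_n(B(z,7r_k))}{\nu_n(B(z,7r_{k+1}))}\leq\frac{\Sigma_h(f)+1}{49\pi\,r_n\,r_{2n+1}^2}=O(64^{5n}).$$
All factors are at least $1$, so at most $n/2+O(1)$ of them exceed $64^{10}$, uniformly in $z$. On the other hand, at each grid point $z\in B(0,\rho+1)$, at least $3n/4$ of these scales are good. So for large $n$ each grid point has a good radius $r=r_k$ such that
\begin{equation}\label{doubling}
\nu_n(B(z,7r))\leq64^{10}\,\nu_n(B(z,r/5)),
\end{equation}
where we used $7/64<1/5$. Extract a covering \eqref{vitali} from these radii.

Choose circuits $\ell_i$ by \eqref{loop} for $\Sigma_h$, and cutoffs with $\Sigma'_h(\psi_i)\leq\Lambda w(z_i,\rho_i)$. Apply Lemma \ref{glue} to the form $\Sigma'_h$. The resulting function $\tilde f_n$ vanishes near $\partial V$, and we extend it by $0$. The weights $w(z_i,\rho_i)$ cancel. By \eqref{doubling} and disjointness,
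$$\Sigma'_h(\tilde f_n)\leq\Lambda^2\sum_i\Gamma_h(f)(B(z_i,7\rho_i))\leq64^{10}\Lambda^2\,\nu_n(B(0,\rho+2)).$$
As $n\to\infty$, $\tilde f_n$ converges uniformly to $f$, and the last mass converges to $\Sigma_h(f)$. Lower semicontinuity gives $\Sigma'_h(f)\leq64^{10}\Lambda^2\,\Sigma_h(f)$.
\end{proof}

\section{Identification of the diffusion}\label{s.id}

\subsection{The Dirichlet form}

\begin{proof}[Proof of Theorem \ref{class}]
Item 1 follows from Propositions \ref{norm}, \ref{expo} and \ref{zeta}, and item 2 from Proposition \ref{compare}.

Suppose $\beta=0$. The form $\Dir$ is itself a self-similar diffusion with $\beta=0$, so
\begin{equation}\label{equiv}
C^{-1}\Dir\leq\Sigma_X\leq C\,\Dir\qquad\text{on }C_c(\C).
\end{equation}
In particular $\F_c=H^1(\C)\cap C_c(\C)$. For a unit vector $e$, let $l_e(x)=\langle e,x\rangle$. For $\varphi\in C_c^\infty(\C)$ and $t>0$, the chain rule gives
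$$\Sigma_X(\varphi\cos tl_e)+\Sigma_X(\varphi\sin tl_e)=\Sigma_X(\varphi)+t^2\int\varphi^2\,d\Gamma_X(l_e),$$
and the same identity holds for $\Dir$. Letting $t\to\infty$ in \eqref{equiv}, we get $C^{-1}dx\leq\Gamma_X(l_e)\leq C\,dx$.

For fixed $x$, the upper density
$$q(x,e)=\limsup_{r\to0}\frac{\Gamma_X(l_e)(B(x,r))}{\pi r^2}$$
is determined by $X$ in any neighbourhood of $x$. By Lemma \ref{gff}(3), it is deterministic. By covariance under translations and rotations, it is a constant $c>0$ that does not depend on $x$ or $e$. Fubini's theorem and Lebesgue's differentiation theorem give $\Gamma_X(l_e)=c\,dx$ almost surely.

By polarization, the mutual energy measures of the two coordinates are $c\,\delta_{ij}\,dx$. By the chain rule, $\Sigma_X=c\,\Dir$ on $C_c^\infty(\C)$. By \eqref{equiv} and density, this extends to $H^1(\C)\cap C_c(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
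By Propositions \ref{expo} and \ref{zeta}, $\beta Q=\zeta=0$. Since $Q>0$, we get $\beta=0$. Theorem \ref{class}(3) then identifies the form.

It remains to see that the process is a time change of Brownian motion. First, $m$ charges no compact polar set $K$. Otherwise $1_K$ would be a non-zero limit in $L^2(m)$ of functions whose energy tends to $0$, and $K$ would be a non-trivial invariant set. So $m$ is the Revuz measure of an additive functional of Brownian motion.

Second, the quasi-support of $m$ is the whole plane. Otherwise some non-zero bounded $g\in H^1(\C)$ with compact support would have a quasi-continuous version vanishing $m$-almost everywhere. Smooth bounded approximations of $g$ would be Cauchy for $\Dir$ and would tend to $0$ in $L^2(m)$. This contradicts the closedness of $\Sigma_X$.

By \cite[Theorem 6.2.1]{FOT}, the time-changed Brownian motion therefore has a regular Dirichlet form, given on the core $C_c^\infty(\C)$ by $\frac12\Dir$. This space is also a core for $\Sigma_X$, so the two forms are proportional.
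\end{proof}

\subsection{The clock and the intrinsic metric}

\begin{proof}[Proof of Corollary \ref{cor}]
Divide $\Sigma_X$ and $m_X$ by $c(X)$. The form is now $\Dir$, which is deterministic and conformally invariant. Hence the measure $\tilde m_X=m_X/c(X)$ is locally determined by $X$, and $\tilde m_{\phi\cdot X}(S)=\tilde m_X(\phi(S))$ for Borel sets $S$.

By Lemma \ref{gff}(3), the upper density of $\tilde m_X$ at a fixed point $x$ is a deterministic number $\theta(x)\in[0,\infty]$. Covariance gives $\theta(x)=|a|^2\theta(ax+b)$ for all $a,b,x$. So $\theta$ is identically $0$ or identically $\infty$. The second case is excluded by Lebesgue's differentiation theorem. Thus $\tilde m_X$ is singular with respect to Lebesgue measure. As in \cite{GRV14}, the constraint $|\nabla f|^2dx\leq\tilde m_X$ then forces $f$ to be constant. This proves item 1.

If $m_X=M$, then $M$ and $M/c(X)$ are both locally determined by $X$. So $c(X)$ is determined by $X$ on any disc, and it is deterministic by Lemma \ref{gff}(2). The form $\Sigma_X$ and a constant multiple of the Liouville Dirichlet form of \cite{GRV14} are both regular on $L^2(M)$, and they agree on $C_c(\C)$. They are therefore equal.
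\end{proof}

\subsection{Absence of drift}

\begin{proof}[Proof of Theorem \ref{drift}]
By Theorem \ref{main}, we may divide by $c(X)$ and assume $\Sigma_X=\Dir$. Then $\A_X$ is strictly local and exactly covariant, and it is bounded on $H^1_0(U)\times H^1_0(U)$ for bounded $U$.

The Schwartz kernel of $\A_X$ is supported on the diagonal. So, locally and for smooth $f,g$,
$$\A_X(f,g)=\sum_{|\alpha|\leq N}\langle b_\alpha,\,g\,\partial^\alpha f\rangle$$
for some distributions $b_\alpha$. Complexify, take $f=\varphi_1e^{itl_e}$ and $g=\varphi_2e^{-itl_e}$, and let $t\to\infty$. Boundedness on $H^1_0$ shows that the terms of order greater than $2$ vanish. The coefficient of $t^2$ is unchanged when $f$ and $g$ are exchanged, so it vanishes by antisymmetry. The term of order $0$ vanishes because $\A_X(f,g)=0$ when $f$ is constant near the support of $g$. Hence
$$\A_X(f,g)=\langle b,\,g\nabla f\rangle$$
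for a vector-valued distribution $b$.

Antisymmetry gives $\operatorname{div}b=0$. Taking $f$ linear near the support of $g$ shows that $b\in H^{-1}_{loc}$. Therefore $b=\nabla^\perp u$ for some $u\in L^2_{loc}(\C)$, unique up to an additive constant.

Fix $x\neq y$. Let $G$ be the upper limit, as $r\to0$, of the difference between the averages of $u$ on $B(x,r)$ and on $B(y,r)$. If a closed disc $D$ avoids $x$ and $y$, then $G$ is determined by $b$ on the connected set $\C\setminus D$, hence by $X|_{\C\setminus D}$. By Lemma \ref{gff}(3), $G$ is deterministic. By Fubini's theorem and Lebesgue differentiation, $b$ is deterministic. Covariance under translations makes $b$ a constant vector, and covariance under the rotation by $\pi$ makes it $0$. The sector condition extends $\A_X=0$ from smooth functions to $\F_c$.
\end{proof}

\subsubsection*{Conclusion}

Among local, scale-invariant and locally irreducible reversible diffusions, the conformal structure is the only feature of an LQG surface that the paths can see. The vanishing of the intrinsic metric is shared by all of them once their clock is intrinsic.

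Let us state the limits of what is proved. We do not remove the scale invariance (A2) or the irreducibility, and we do not treat drifts that violate the sector condition. We identify the clock only when the symmetrizing measure is the Liouville measure. For $\beta\neq0$, Theorem \ref{class} gives uniqueness up to bounded factors and says nothing about existence.

At a formal level, the forms \eqref{competitor} explain the role of two of our hypotheses. They are covariant under similarities, up to a constant, but a general change of coordinates multiplies their integrand by $|\phi'|^{\beta Q}$. One should therefore expect Theorem \ref{main} to fail if (A3) is restricted to similarities, or if $Q=0$.

\appendix
\section{Index of notations}\label{index}

\begin{itemize}
\item $X$, $h$: massive and massless free fields; $h_r(z)$: circle average,
\item $\phi\cdot X$: change of coordinates \eqref{coord},
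\item $M$: Liouville measure; $m$: symmetrizing measure of the diffusion,
\item $(\Sigma,\F)$, $\Gamma$: Dirichlet form and energy measure; $\Dir$: Euclidean Dirichlet integral,
\item $\F_c$, $\F_{loc}(V)$: continuous functions in $\F$ with compact support, or locally in $\F$,
\item $\sC(z,r)$, $\sL(z,r)$: cutoff and circuit constants,
\item $\beta$, $\zeta$: exponents of \eqref{scaling}; $w(z,r)=r^\zeta e^{\beta h_{16r}(z)}$; $r_k=64^{-k}$.
\end{itemize}

\end{document}
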